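\documentclass[11pt,letterpaper]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{palatino}
\usepackage[text={6.5in, 8.5in}, centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\title[Reversal of the vorticity]{A spatially localized reversal of the vorticity at singularities of the 3D NSE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a mild, \emph{purely geometric} condition on the vorticity rules out blow-up in the 3D Navier-Stokes equations even if it degenerates as the time $T$ in question is approached. The vorticity is only required to lie in a cone, in the mean, on balls that may shrink almost like $(T-t)^{2/5}$, and above a level that may grow almost like $(T-t)^{-1}$. No Type I bound is assumed. Consequently, near every first singularity the intense vorticity turns by more than a right angle over distances $(T-t)^{2/5-\eps}$.
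\end{abstract}

\maketitle

\section{Introduction}

\noindent The velocity $u$ and the pressure $p$ of an incompressible fluid of unit viscosity, filling $\R^3$ and driven by a smooth force $f$ (possibly zero), obey the Navier-Stokes equations (3D NSE)
\[
 u_t+(u\cdot\nabla)u=-\nabla p+\triangle u+f,\qquad \dv u=0 .
\]
The vorticity $\omega=\curl u$ then satisfies
\begin{equation}\label{vort}
 \omega_t-\triangle\omega=\curl(u\times\omega)+\curl f ,
\end{equation}
and its direction will be denoted by $\xi=\omega/|\omega|$. Throughout, $T$ is the first possible blow-up time.

Leray's energy bound and Constantin's $L^1$-bound on $\omega$ \cite{Co90} are both supercritical, and it is natural to ask how much of the gap can be closed by the geometry of $\xi$ alone. Constantin and Fefferman \cite{CF} proved regularity when $\xi$ is Lipschitz in the region of intense vorticity. Beir\~ao da Veiga and Berselli \cite{BB} allowed a H\"older exponent $\alpha\ge\frac12$, with a H\"older constant in $L^s(0,T)$, $\frac2s=\alpha-\frac12$; smaller exponents are posed as a problem in \cite{BdV}. Under a Type I bound, uniform continuity is enough \cite{GM}, even on sets shrinking at the parabolic rate \cite{BP}. Lei, Ren and Tian \cite{LRT} need no Type I bound if all the vorticity above a fixed level lies in one fixed double cone.

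Bradshaw and Gruji\'c considered much rougher configurations, some wild in time \cite{BG14} and some wild in space \cite{BG15}. In both cases they improved the $L^1$-bound to $L\log L$, which decides a particular criticality scenario in favor of the diffusion. The assumption in \cite{BG15} is that the mean oscillations of $\xi$ decay like $1/|\log r|$. Gruji\'c \cite{Gr26} has since used it to exclude a class of point singularities with $\omega\in L^\infty_tL^{3/2,\infty}_x$.

Our aim is to obtain \emph{regularity}, with no scenario and no scale-invariant bound, from a condition that is wild in space and in time at once (Theorem \ref{main}). Its simplest instance reads
\[
 \omega(x,t)\cdot\omega(y,t)\ge0\quad\text{whenever}\quad |x-y|\le\ell(t)\ \text{ and }\ |\omega(x,t)|,\,|\omega(y,t)|\ge(T-t)^{-a},
\]
where $a<1$, and $1/\ell\in L^q(0,T)$ for some $q>\frac52$. Thus the coherence length may collapse, and nothing is asked of the vorticity below a level close to the Beale-Kato-Majda rate \cite{BKM}. In particular, \emph{any} H\"older exponent $\alpha>0$ of $\xi$ prevents blow-up, and the H\"older constant need only belong to $L^s(0,T)$ with $s>\frac5{2\alpha}$. Mean oscillations of order $1/|\log r|$ also prevent blow-up, whatever their size, if the means are taken with respect to $|\omega|\,dx$.

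Read in the opposite direction, the theorem is an unconditional statement about singularities (Corollary \ref{reversal}). It applies to the blow-up with a smooth force constructed in \cite{OAI, LR26}. Its exponent $\frac25$ is the one found in the \emph{a priori} scale of sparseness of Bradshaw, Farhat and Gruji\'c \cite{BFG}.

Some limitations should be stated. Our condition sees the orientation of $\xi$, so it does not contain the results of \cite{CF, BB, LRT} for antiparallel vorticity. For the unweighted condition of \cite{BG15}, we obtain regularity only if the oscillation constant is small, or under an additional supercritical bound. We do not obtain an unconditional $L\log L$ estimate.

The closest earlier work is \cite{LRT}, to which we owe the idea that a cone condition turns the flux of the vorticity into a critical and coercive quantity. There, the flux is controlled from a regular region at a fixed distance. This is not possible once the coherence length collapses: at the scale $\ell$, the energy allows a flux as large as $\ell^{-1/2}$. The new ingredient is a bootstrap that alternates between geometry and dynamics. Coherence carries a bound on the flux from one scale to the next with only a summable loss, and an approximate Kelvin theorem carries it forward in time. A bound $r^{-\beta}$ on the flux at the scale $r$ is thereby improved by a fixed power of $r$, and finitely many rounds lead from the energy scaling $\beta=\frac12$ to the critical scaling $\beta=0$. We conclude by a blow-up argument in the spirit of \cite{KNSS, GM} and by unique continuation \cite{ESS}. Frames moving with an averaged velocity were used by Vasseur \cite{Va}, and the localization goes back to Neustupa and Penel \cite{NP}.

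\section{A detour through harmonic analysis, partial regularity and cones}

Here we record the known facts used in the proof, together with one elementary lemma. We write $B_r=B(0,r)$ and $Q_r(x,t)=B(x,r)\times(t-r^2,t)$. Fix a radial $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$, and let $\chi_r=r^{-3}\chi(\cdot/r)$. Vector test functions are scaled by $\Phi^r=r^{-1}\Phi(\cdot/r)$, so that $\int\omega\cdot\Phi^r$ has the dimension of a circulation.

\medskip

\texttt{Dyadic Biot-Savart law}

Let $\Delta_j$ be the Littlewood-Paley projection to frequencies between $2^{j-1}$ and $2^{j+1}$. Then $\Delta_ju=K_j*\omega$, where $K_j=2^{2j}K(2^j\cdot)$ and $K$ is a matrix of Schwartz functions. Set
\[
 m(r)=\sup_{x\in\R^3}\frac1r\int_{B(x,r)}|\omega| .
\]
For $\rho\le r$ we have $m(\rho)\le(r/\rho)\,m(r)$ and, by covering, $m(r)\lesssim(r/\rho)^2m(\rho)$. The decay of $K$ gives
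\begin{equation}\label{LP1}
 \|K_j*\omega\|_\infty\lesssim\min\bigl\{2^jm(2^{-j}),\,2^{-j}\|\omega\|_\infty\bigr\},
 \qquad \frac1r\int_{B(x,r)}|K_j*\omega|\lesssim2^{-j}m(r).
\end{equation}
Since $\widehat\chi$ has no zeros in the closed unit ball, we also have
\begin{equation}\label{LP2}
 2^j\|\Delta_ju\|_\infty+\|\nabla\Delta_ju\|_\infty\lesssim\|\chi_r*\omega\|_\infty,\qquad r=2^{-j-1}.
\end{equation}

\medskip

\texttt{John-Nirenberg inequality} \ (\cite{JN})

If the mean oscillation of $g$ is at most $\eta$ on every subcube of a cube $I$, then
\[
 \bigl|\{x\in I:\ |g-g_I|>\tfrac14\}\bigr|\le C\,e^{-c_0/\eta}\,|I| ,
\]
where $g_I$ is the mean of $g$, and $C$ and $c_0$ are absolute constants.

\medskip

\texttt{Partial regularity at the final time} \ (\cite{CKN, Lin, LS, Se62})

Let $(v,\pi)$ be a suitable weak solution on $\R^3\times(t_0,T)$, with $v\in L^\infty_tL^2_x\cap L^2_tH^1_x$ and $\pi\in L^{3/2}$ on every $B_R\times(t_0,T)$, and with a force in $L^\infty_tH^k_x$ for all $k$. The point $(x,T)$ is \emph{regular} if $v$ is bounded in some $Q_r(x,T)$, and \emph{singular} otherwise. At a regular point, all spatial derivatives of $v$ are bounded in a smaller cylinder. The set of $x$ for which $(x,T)$ is singular is closed and has zero one-dimensional Hausdorff measure. In particular, its complement is connected.

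A sequence of unforced suitable weak solutions that is bounded in the above norms has a subsequence converging to a suitable weak solution. The velocities converge strongly in $L^3_{loc}$, and weakly in $L^2_{loc}(\R^3)$ at each time up to and including $T$.

\medskip

\texttt{Unique continuation} \ (\cite[Theorem 4.1]{ESS})

Suppose that $Z$, $\nabla Z$, $\nabla^2Z$ and $Z_t$ are bounded in $Q_r(x,T)$, that $|Z_t-\triangle Z|\le C(|Z|+|\nabla Z|)$, and that $|Z(y,t)|\le C_k(|y-x|+\sqrt{T-t})^k$ for every $k$. Then $Z(\cdot,T)=0$ in $B(x,r)$.

\medskip

\texttt{Comparison of two fluxes}

Fix $\kappa\in(0,\frac12]$. For a unit vector $e$, the failure of $z\in\R^3$ to lie in the cone $\{z\cdot e\ge\kappa|z|\}$ is measured by
\[
 D_e(z)=(\kappa|z|-z\cdot e)_+ .
\]
Let $h$ be smooth and non-decreasing, with $h=0$ on $(-\infty,-2]$, $h=1$ on $[2,\infty)$, and $h'\ge\frac14$ on $[-1,1]$. Let $L\ge4$ be a power of $2$ such that $6\|\nabla\chi\|_\infty\le\kappa L$. Put $\theta=1/L$ and
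\[
 \varphi_e(x)=\chi(x)\,\nabla\bigl[h(L\,e\cdot x)\bigr].
\]
This is a non-negative multiple of $e$, of length at least $1$ on $B_\theta$, and $\int\omega\cdot\varphi_e$ is a smoothed flux through a disc normal to $e$. The lemma below expresses that a smaller disc carries less flux. It is essential that the two normals need not be related.

\begin{lemma}\label{cal}
For all unit vectors $e$ and $e'$,
\[
 \varphi_e-\varphi_{e'}^{\theta}=A+A'+\nabla g ,
\]
where $A,A',g\in C_c^\infty(B_1)$ are bounded in $C^3$ in terms of $\kappa$, $A=\varphi_e$ outside $B_{1/2}$, and
\begin{equation}\label{dual}
 z\cdot A\ge-C(\kappa)D_e(z),\qquad z\cdot A'\ge-C(\kappa)D_{e'}(z)\qquad\text{for all }z\in\R^3 .
\end{equation}
\end{lemma}

\begin{proof}
Let $b(x)=3\theta\chi(2x)$, so that $|\nabla b|\le\kappa$, and set
\[
 G=h(L\,e\cdot x),\qquad G_\pm=h\bigl(L(e\cdot x\pm b)\bigr),\qquad H=h(L^2e'\cdot x).
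\]
We have $G_+\ge G_-$ everywhere, $G_\pm=G$ outside $B_{1/2}$, and $G_+=1$, $G_-=0$ on $B_\theta$. Hence $g=G-(1-H)G_--HG_+$ vanishes outside $B_{1/2}$. Since $\varphi_{e'}^\theta=\chi(x/\theta)\nabla H$, the identity holds with
\[
 A=\chi\,\bigl[(1-H)\nabla G_-+H\nabla G_+\bigr],\qquad A'=\bigl(G_+-G_--\chi(x/\theta)\bigr)\nabla H .
\]
At each point, $A=s(e+\eta)$ and $A'=s'e'$ with $0\le s,s'\le C(\kappa)$ and $|\eta|\le\kappa$. This implies (\ref{dual}).
\end{proof}

\section{Setting and the results}

Let $T<\infty$, let $f\in L^\infty(0,T;H^k)$ for every $k$, and let $u$ be a solution of the 3D NSE belonging to $C([0,T);H^k)$ for every $k$. After a shift of the initial time, this covers any Leray solution with $\omega_0\in L^2$, up to its first blow-up. The only \emph{a priori} bound we use is
\[
 \sup_{t<T}\|u(t)\|_2^2+\int_0^T\|\nabla u(t)\|_2^2\,dt<\infty .
\]

Fix $\kappa\in(0,\frac12]$, a threshold $\Lambda$, and a non-decreasing function $\delta\ge0$ on $(0,1]$, such that
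\[
 \Lambda(t)=\Lambda_0\,(T-t)^{-a},\quad 0<a<1,\qquad\text{and}\qquad \int_0^1\delta(r)\,\frac{dr}r<\infty .
\]
A ball $B$ of radius $r\le1$ is called \emph{coherent} at time $t$ if there is a unit vector $e$, an \emph{axis} of $B$, such that
\begin{equation}\label{coh}
 \int_B\bigl(\kappa|\omega|-\omega\cdot e\bigr)_+\,dx\le\delta(r)\Bigl(r+\int_B|\omega|\,dx\Bigr)+\Lambda(t)\,r^3 .
\end{equation}
The axis may depend on the ball and on the time in an arbitrary way. The cone may be as close to a half-space as we wish, and $\Lambda_0$ may be large.

\begin{theorem}\label{main}
Let $\ell:(0,T)\to(0,1]$ be measurable, with
\[
 \int_0^T\ell(t)^{-q}\,dt<\infty\qquad\text{for some }q>\tfrac52 .
\]
Suppose that for almost every $t\in(0,T)$, every ball of radius at most $\ell(t)$ contained in $B(x_0,R_0)$ is coherent. Then $(x_0,T)$ is a regular point.
\end{theorem}

\begin{corollary}\label{reversal}
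Let $(x_0,T)$ be a singular point, $0<\gamma<\frac25$ and $0<a<1$. Then there are $t_k\uparrow T$ and $x_k,y_k\to x_0$ such that
\[
 |x_k-y_k|\le(T-t_k)^\gamma,\qquad |\omega(x_k,t_k)|,\ |\omega(y_k,t_k)|\ge(T-t_k)^{-a},\qquad \omega(x_k,t_k)\cdot\omega(y_k,t_k)<0 .
\]
\end{corollary}

\begin{corollary}\label{criteria}
The point $(x_0,T)$ is regular if one of the following holds in $B(x_0,R_0)\times(0,T)$.

\emph{(i)} For some $\alpha\in(0,1]$, $s>\frac5{2\alpha}$ and $g\in L^s(0,T)$,
\[
 |\xi(x,t)-\xi(y,t)|\le g(t)\,|x-y|^\alpha\qquad\text{whenever }\ |\omega(x,t)|,\ |\omega(y,t)|\ge\Lambda(t).
\]
In particular, it suffices that $\nabla\xi\in L^s_tL^p_x$ with $\frac5{2s}+\frac3p<1$.

\emph{(ii)} There is a non-decreasing $\phi\geq 0$ with $\int_0^1\phi(r)^2\,\frac{dr}r<\infty$ such that, on every ball $B$ of small radius $r$ on which $\omega\not\equiv0$,
\[
 \int_B|\xi-\xi_B|^2\,|\omega|\,dx\le\phi(r)^2\int_B|\omega|\,dx,\qquad \xi_B=\frac{\int_B\xi\,|\omega|\,dx}{\int_B|\omega|\,dx}.
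\]
For example, $\phi(r)=M/|\log r|$ for small $r$ is admissible, with any $M$.

\emph{(iii)} The mean oscillation of $\xi$ on cubes of side $r<\frac12$ is at most $M/|\log r|$, and either $M\le c_0/3$, or $\omega\in L^\infty_tL^p_x$ for some $p$ with $p'<3+c_0/M$. (For every $M$, this allows some $p<\frac32$.)
\end{corollary}

\begin{remark}
The exponent $\frac52$ is the one for which $\|u\|_2\,\ell^{-5/2}$ is an inverse time. We do not know whether the theorem holds for $2\le q\le\frac52$.

On the other hand, a blow-up with $\|u(t)\|_\infty\lesssim(T-t)^{-1/2}$ has $|\omega|\lesssim(T-t)^{-1}$ and $|\nabla\omega|\lesssim(T-t)^{-3/2}$. All balls are then coherent if $a=1$, and those of radius at most $(T-t)^{3/2-a}$ are coherent if $a<1$. Such a blow-up would show that neither $a=1$ nor $q<2$ can be allowed. An unforced Type I blow-up has been announced by Alp\"oge and Buckmaster; see \cite[Section 1.3]{LR26}.
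\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\Lambda\ge1$ and $\delta(r)\ge r$. At any fixed time all sufficiently small balls are then coherent, so after changing $\ell$ on a null set the hypothesis holds for every $t$. By the energy bound, we may also decrease $\ell$ so that
\begin{equation}\label{enst}
 \|\nabla u(t)\|_2\le\ell(t)^{-q/2}.
\end{equation}
Implicit constants may depend on the solution and on the fixed parameters, but not on radii, points, times, axes, or the number of scales involved.

\bigskip

\texttt{localization}

By partial regularity, some sphere $|x-x_0|=R<R_0$ contains no singular point. Hence $u$ and its spatial derivatives are bounded, up to time $T$, near a shell $S=\{R-d\le|x-x_0|\le R+d\}$. Let $\Psi=(-\triangle)^{-1}\omega$, so that $u=\curl\Psi$. With $F=f-\dv(u\otimes u)$,
\[
 \Psi_t=-\omega+(-\triangle)^{-1}\curl F,\qquad p=-(-\triangle)^{-1}\dv F .
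\]
The kernels are smooth off the diagonal, $u$ and $f$ are bounded in $L^2$, and $u\otimes u$ is bounded in $L^1$. Therefore $\Psi$, $\Psi_t$, $p$ and all their spatial derivatives are bounded on $S\times(0,T)$.

Take $\psi\in C_c^\infty(B(x_0,R+d))$ equal to $1$ on $B(x_0,R)$. The pair $(\curl(\psi\Psi),\psi p)$ agrees with $(u,p)$ on $B(x_0,R)$, and solves the 3D NSE with a force of the same class as $f$. A ball of radius at most $d/2$ either lies in $B(x_0,R)$ or avoids $B(x_0,R-d)$. In the second case the new vorticity is uniformly bounded on it, and the ball is coherent once $\Lambda_0$ is increased.

We may thus assume that \emph{all} balls of radius at most $\ell(t)$ are coherent, and that (\ref{enst}) holds for the new solution. We shall prove that $\omega$ is bounded on $\R^3\times(0,T)$. Together with the energy bound, this implies that $u$ is bounded.

Fix $\eps>0$ with
\begin{equation}\label{eps}
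 q>\tfrac52+2\eps,\qquad 3\eps\le2(1-a).
\end{equation}
Let $r_*\le\frac12$ be so small that $4r_*^2\le T$ and, by Chebyshev's inequality,
\begin{equation}\label{good}
 \bigl|\{t:\ \ell(t)<r\}\bigr|\le Cr^q<r^{\frac52+2\eps}\qquad\text{for }r\le r_* .
\end{equation}
We also require $\int_0^{2r_*}\delta(r)\,\frac{dr}r$ to be small in terms of $\kappa$. This is used twice below to absorb a term.

\bigskip

\texttt{transport of the flux}

Let $u_{x,r}$ be the mean of $u$ over $B(x,r)$, and put
\[
 E(r,t)=\sup_x\frac1r\int_{B(x,r)}|u-u_{x,r}|^2,\qquad I(r;t,t')=\frac1{r^2}\int_t^{t'}\bigl(1+E(r,s)\bigr)\,ds .
\]
We write $[\Phi]_{x,t}=\int\omega(x+y,t)\cdot\Phi(y)\,dy$. Let $r\le1$, let $X$ solve $\dot X=u_{X,r}$, and let $w(y,t)=u(X(t)+y,t)-\dot X(t)$. For $\Phi\in C_c^\infty(B_1)$, testing the momentum equation with $\curl\Phi^r$ removes the pressure and gives
\[
 \frac d{dt}[\Phi^r]_{X(t),t}=\int w\otimes w:\nabla\curl\Phi^r+w\cdot\triangle\curl\Phi^r+f(X+y,t)\cdot\curl\Phi^r\ dy .
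\]
Up to the factor $C\|\Phi\|_{C^3}$, the three terms are bounded by $r^{-2}E$, $r^{-2}E^{1/2}$ and $r$. Hence, for $t\le t'$,
\begin{equation}\label{kelvin}
 \bigl|[\Phi^r]_{X(t'),t'}-[\Phi^r]_{X(t),t}\bigr|\lesssim\|\Phi\|_{C^3}\,I(r;t,t').
\end{equation}

\bigskip

\texttt{a chain of scales}

Let $r_n=\theta^nr_0$ with $r_0\le r_*$, and let $0<t_0\le\dots\le t_N<T$ satisfy $\ell(t_n)\ge r_n$. Set $m_n=m(r_n,t_n)$ and $I_n=I(r_{n+1};t_n,t_{n+1})$. We claim that
\begin{equation}\label{chain}
 m_N\lesssim1+m_0+\sum_{n\le N}\Lambda(t_n)\,r_n^2+\sum_{n<N}I_n .
\end{equation}

Take any point $x_N$. Working backwards, let $x_n=X(t_n)$, where $\dot X=u_{X,r_{n+1}}$ and $X(t_{n+1})=x_{n+1}$. Let $e_n$ be an axis of $B(x_n,r_n)$ at time $t_n$, so that
\[
 \frac1{r_n}\int_{B(x_n,r_n)}D_{e_n}\bigl(\omega(x,t_n)\bigr)\,dx\le d_n:=\delta(r_n)(1+m_n)+\Lambda(t_n)\,r_n^2 .
\]
Abbreviate $[\,\cdot\,]_n=[\,\cdot\,]_{x_n,t_n}$, and consider the fluxes $F_n=[\varphi_{e_n}^{r_{n+1}}]_n$.

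Apply Lemma \ref{cal} with $e=e_n$ and $e'=e_{n+1}$, scaled to the radius $r=r_{n+1}$. The gradient does not contribute, since $\dv\omega=0$. We use (\ref{dual}) for $A'$ at the later time, then (\ref{kelvin}), and then (\ref{dual}) for $A$ at the earlier time:
\begin{align*}
 F_{n+1}&=[(\varphi_{e_n}-A)^r]_{n+1}-[(A')^r]_{n+1}\\
 &\le[(\varphi_{e_n}-A)^r]_{n+1}+Cd_{n+1}\\
 &\le[(\varphi_{e_n}-A)^r]_{n}+Cd_{n+1}+CI_n\\
 &\le F_n+C(d_n+d_{n+1})+CI_n .
\end{align*}
The coefficient of $F_n$ is exactly one, so these inequalities can be summed. At the two ends,
\[
 F_0\lesssim m_0,\qquad \frac1{r_N}\int_{B(x_N,\theta^2r_N)}|\omega(x,t_N)|\,dx\le CF_N+Cd_N .
\]
Taking the supremum over $x_N$ and covering, we obtain
\[
 m_N\le C(\kappa)\Bigl(m_0+\sum_{n\le N}d_n\Bigr)+C\sum_{n<N}I_n .
\]
The same argument applies to each shorter chain, so the right side bounds $\max_{n\le N}m_n$. Since $\sum_n\delta(r_n)\le2\int_0^{2r_*}\delta(r)\frac{dr}r$ is small, the terms $\delta(r_n)m_n$ can be absorbed. This proves (\ref{chain}).

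\bigskip

\texttt{local energy}

For $0\le\beta\le\frac12$, consider the property
\begin{equation}\tag{$P_\beta$}
 r^2\|\chi_r*\omega(t)\|_\infty\lesssim r^{-\beta}+\Lambda(t)\,r^2\qquad\text{for all }0<r\le1,\ 0<t<T .
\end{equation}
Since $\|\chi_r*\omega\|_\infty\lesssim\|\nabla\chi_r\|_2\|u\|_2\lesssim r^{-5/2}$, the energy bound gives $(P_{1/2})$. Assume $(P_\beta)$ in this step and the next.

Let $\rho\le\min\{\ell(t),r_*\}$. Multiply the inequality $\kappa|\omega|\le\omega\cdot e+D_e(\omega)$ by $\chi((\cdot-x)/\rho)$, where $e$ is an axis of $B(x,\rho)$, and integrate. By covering,
\[
 m(\rho,t)\le C(\kappa)\Bigl(\rho^2\|\chi_\rho*\omega(t)\|_\infty+\delta(\rho)\bigl(1+m(\rho,t)\bigr)+\Lambda(t)\rho^2\Bigr).
\]
Absorb the term $\delta(\rho)m(\rho,t)$, and apply (\ref{chain}) with $r_0=\rho$ and all the times equal to $t$. The result is
\begin{equation}\label{morrey}
 \sup_{\rho'\le\rho}m(\rho',t)\lesssim\rho^{-\beta}\qquad\text{if }\ \rho\le\min\{\ell(t),r_*\}\ \text{ and }\ \Lambda(t)\lesssim\rho^{-2-\beta}.
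\end{equation}

Now let $r\le r_*$ and $\Lambda(t)\lesssim r^{-2-\beta}$, and put $\rho=\min\{r,\ell(t)\}$. We estimate $E(r,t)^{1/2}$ by splitting $u=\sum\Delta_ju$ into four ranges, as in the Brezis-Gallouet inequality \cite{BrGa}.

\begin{itemize}
\item The sum over $2^j\le1/r$ has gradient $O(r^{-2-\beta}\log\frac1r)$, by (\ref{LP2}), $(P_\beta)$ and, for $j<0$, the energy bound. By the Poincar\'e inequality it contributes $O(r^{-\beta}\log\frac1r)$.
\item For $1/r<2^j\le1/\rho$, (\ref{LP2}) and $(P_\beta)$ give $\|\Delta_ju\|_\infty\lesssim2^{j(1+\beta)}$. These terms contribute $O(r\rho^{-1-\beta})$ in total.
\item For $1/\rho<2^j\le\rho^{-q}$, (\ref{LP1}) and (\ref{morrey}) give
\[
 \frac1r\int_{B(x,r)}|\Delta_ju|^2\lesssim m(2^{-j},t)\,m(r,t)\lesssim r^2\rho^{-2-2\beta}.
\]
These terms contribute $O(r\rho^{-1-\beta}\log\frac1\rho)$ in total.
\item The sum over $2^j>\rho^{-q}$ contributes $O(r^{-1/2}\rho^q\|\nabla u\|_2)$, which is $O(1)$ by (\ref{enst}).
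\end{itemize}

Each contribution is $O(r\rho^{-1-\beta}\log\frac1\rho)$. Since also $E\lesssim1/r$ by the energy bound,
\begin{equation}\label{energy}
 r^{-2}\bigl(1+E(r,t)\bigr)\lesssim\min\bigl\{r^{-3},\ \rho^{-2-2\beta-\eps}\bigr\}.
\end{equation}

Put $\mu=2+\beta+2\eps$. We deduce that, for $r\le r_*$,
\begin{equation}\label{gain}
 I(r;t,t')\lesssim r^{\eps-\beta}\qquad\text{if }\ t'-t\lesssim r^\mu\ \text{ and }\ \Lambda(t')\lesssim r^{-2-\beta}.
\end{equation}
Indeed, the times at which $\ell\ge r$ contribute $O(r^{\mu-2-2\beta-\eps})=O(r^{\eps-\beta})$. At the other times $\rho=\ell$, and we take the geometric mean of the two bounds in (\ref{energy}), with weights $\frac\beta3$ and $1-\frac\beta3$. This gives $r^{-\beta}\ell^{-\sigma}$, where
\[
 \sigma=\Bigl(1-\frac\beta3\Bigr)(2+2\beta+\eps)\le2+\frac43\beta-\frac23\beta^2+\eps\le\frac52+\eps .
\]
Finally, $\int_{\{\ell<r\}}\ell^{-\sigma}dt\le r^{q-\sigma}\int_0^T\ell^{-q}dt\lesssim r^\eps$ by (\ref{eps}).

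\bigskip

\texttt{lowering the exponent}

We show that $(P_\beta)$ implies $(P_{\beta'})$ with $\beta'=\max\{\beta-\frac\eps2,0\}$. Fix $r$ and $t$. The required bound is clear if $t\le T/2$ or $r\ge r_*$, and it follows from $(P_\beta)$ if $\Lambda(t)\ge r^{-2-\beta}$. Assume that none of these holds.

Write $r=r_N=\theta^Nr_0$ with $\theta r_*<r_0\le r_*$. Since $\mu\le\frac52+2\eps$, (\ref{good}) provides times
\[
 t_n\in\bigl(t-2r_n^\mu,\ t-r_n^\mu\bigr)\qquad\text{with}\qquad\ell(t_n)\ge r_n,\qquad 0\le n\le N .
\]
They are positive, and they increase because $2\theta^\mu<1$. By (\ref{eps}) we have $a\mu\le2+\beta-\eps$. As $T-t_n>r_n^\mu$, it follows that
\[
 \Lambda(t_n)\lesssim r_n^{-2-\beta+\eps}.
\]
Hence (\ref{gain}) applies to each $I_n$, and it also applies to $I(r;t_N,t)$. Moreover $m_0\lesssim1$, by (\ref{enst}) and $\ell(t_0)\ge\theta r_*$.

Use (\ref{kelvin}) on $[t_N,t]$, with $\Phi$ equal to $\chi$ times a coordinate vector and with $X(t)$ arbitrary. Then use (\ref{chain}). This gives
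\[
 r^2\|\chi_r*\omega(t)\|_\infty\lesssim m_N+I(r;t_N,t)\lesssim1+\sum_{n\le N}r_n^{\eps-\beta}\le1+r^{-\beta'}\sum_{n\le N}r_n^{\eps/2}\lesssim r^{-\beta'} .
\]
Starting from $(P_{1/2})$, we reach $(P_0)$ in finitely many steps. In particular, (\ref{morrey}) holds with $\beta=0$.

\bigskip

\texttt{zooming in}

Suppose that $\omega$ is unbounded, and fix $a'\in(a,1)$. By the Beale-Kato-Majda criterion, $\|\omega(t)\|_\infty$ is not $O((T-t)^{-a'})$. Passing to the times at which the running maximum is attained, we find $t_k\to T$ and $x_k$ with
\[
 \lambda_k:=|\omega(x_k,t_k)|=\max_{t\le t_k}\|\omega(t)\|_\infty\ge(T-t_k)^{-a'} .
\]
Thus $\Lambda(t)\lesssim\lambda_k^{a/a'}$ for $t\le t_k$. Choose integers $j_k$ and $i_k$ with $4^{j_k}\le\lambda_k<4^{j_k+1}$ and $4^{i_k}\simeq\lambda_k^{a/a'}$. Put $\rho_k=2^{-j_k}$ and $U_k=\sum_{j\le i_k}\Delta_ju$. By $(P_0)$ and (\ref{LP2}), for $t\le t_k$,
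\begin{equation}\label{split}
 \rho_k^2\|\nabla U_k\|_\infty\lesssim\lambda_k^{a/a'-1}\log\lambda_k\to0,\qquad \|\Delta_ju\|_\infty\lesssim2^j\quad(j>i_k).
\end{equation}

Let $\dot X_k=U_k(X_k,t)$ with $X_k(t_k)=x_k$. For $t=t_k+\rho_k^2s$, $s\le0$, define
\[
 v_k(y,s)=\rho_k\bigl(u(X_k(t)+\rho_ky,t)-\dot X_k(t)\bigr),\qquad \zeta_k=\curl v_k .
\]
Then $|\zeta_k|\le4$ and $|\zeta_k(0,0)|\ge1$. By (\ref{split}) and (\ref{LP1}),
\[
 v_k=\sum_{j>i_k-j_k}K_j*\zeta_k+o(1)\,|y|,\qquad \|K_j*\zeta_k\|_\infty\lesssim2^{-|j|}\quad(j>i_k-j_k),
\]
and $i_k-j_k\to-\infty$. By (\ref{vort}),
\[
 \partial_s\zeta_k-\triangle\zeta_k=\curl(v_k\times\zeta_k)+O(\rho_k^4).
\]
The fields $v_k\times\zeta_k$ are locally uniformly bounded, so the $\zeta_k$ are locally uniformly H\"older continuous. Along a subsequence, $\zeta_k\to\zeta$ and $v_k\to v$ locally uniformly on $\R^3\times(-\infty,0]$, where
\begin{equation}\label{limit}
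 v=\sum_{j\in\mathbb Z}K_j*\zeta\in L^\infty,\qquad \curl v=\zeta,\qquad |\zeta(0,0)|\ge1 .
\end{equation}

The limit satisfies $\partial_s\zeta-\triangle\zeta=-\curl\dv(v\otimes v)$. Convolve this equation with $K_j$ and sum over $j$. The low frequencies are summable, since the $j$-th nonlinear term is $O(2^j)$. We find that $v$ solves the unforced 3D NSE with the pressure $\pi=R_iR_l(v_iv_l)\in L^\infty_sBMO$, the $R_i$ being the Riesz transforms. Thus $v$ is a bounded ancient mild solution, and it is smooth with bounded derivatives \cite{KNSS}.

Fix $R>0$ and $s\le0$. By (\ref{good}), the rescaled times at which $\ell<R\rho_k$ form a set of measure $O(R^q\rho_k^{q-2})$, which tends to zero. Hence there are $s_k\to s$, $s_k\le0$, at which $\ell\ge R\rho_k$. At these times we apply (\ref{morrey}), with $\beta=0$, and (\ref{coh}) to balls of radius $R\rho_k$. Since $\Lambda\rho_k^2\to0$, the first gives
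\begin{equation}\label{M}
 \int_{B(y,R)}|\zeta(\cdot,s)|\le CR\qquad\text{for all }y\in\R^3,\ R>0,\ s\le0 .
\end{equation}
Since also $\delta(R\rho_k)\to0$, the second gives a unit vector $e_R$ with $D_{e_R}(\zeta(\cdot,0))=0$ on $B_R$. Letting $R\to\infty$ along a subsequence, we obtain a unit vector $e$ such that
\begin{equation}\label{cone}
 \zeta(\cdot,0)\cdot e\ge\kappa\,|\zeta(\cdot,0)|\qquad\text{on }\R^3 .
\end{equation}

\bigskip

\texttt{zooming out}

It remains to show that (\ref{limit}), (\ref{M}) and (\ref{cone}) are incompatible. Let $v^{(n)}(y,s)=L^nv(L^ny,L^{2n}s)$, with vorticity $\zeta^{(n)}$ and pressure $\pi^{(n)}$. The series representation in (\ref{limit}), as well as (\ref{M}) and (\ref{cone}), are invariant under this scaling.

We first bound the local energies, by a standard argument (cf.\ \cite{Se07}). By (\ref{LP1}) and (\ref{M}), the norm of $K_j*\zeta^{(n)}$ in $L^{5/3}$ of a unit ball is $O(\min\{2^j,2^{-j/5}\})$. Hence
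\[
 \|v^{(n)}(s)\|_{L^{5/3}(B(y,1))}\lesssim1 .
\]
Let $\mathcal A$, $\mathcal C$ and $\mathcal D$ be the suprema, over $y\in\R^3$ and $s\le0$, of
\[
 \int_{B(y,1)}|v^{(n)}(s)|^2,\qquad\iint_{Q_1(y,s)}|v^{(n)}|^3,\qquad\iint_{Q_1(y,s)}|\nabla v^{(n)}|^2 .
\]
They are finite for each $n$. On $B(y,2)$, up to a function of time,
\[
 \pi^{(n)}=R_iR_l\bigl(\mathbf 1_{B(y,4)}v^{(n)}_iv^{(n)}_l\bigr)+O\Bigl(\int_{|z-y|>4}\frac{|v^{(n)}(z,s)|^2}{|z-y|^4}\,dz\Bigr),
\]
and the right side is $O(\mathcal C^{2/3})$ in $L^{3/2}(Q_2(y,s))$. The local energy identity therefore gives
\[
 \mathcal A+\mathcal D\lesssim\mathcal C^{2/3}+\mathcal C .
\]
On a unit ball, $\|w\|_3^3\lesssim\|w\|_{5/3}^{15/13}\bigl(\|w\|_{5/3}+\|\nabla w\|_2\bigr)^{24/13}$, whence $\mathcal C\lesssim(1+\mathcal D)^{12/13}$. Since $\frac{12}{13}<1$, all three quantities are bounded uniformly in $n$.

A subsequence of $v^{(n)}$ thus converges to a suitable weak solution $V$ on $\R^3\times(-\infty,0)$. Let $Z=\curl V$. By (\ref{M}), $Z(0)$ is the weak-$*$ limit of the measures $\zeta^{(n)}(\cdot,0)\,dy$, and
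\begin{equation}\label{ZM}
 |Z(0)|\bigl(B(y,R)\bigr)\le CR\qquad\text{for all }y\text{ and }R .
\end{equation}

Consider the fluxes $\Gamma_n=\int\zeta^{(n)}(y,0)\cdot\varphi_e(y)\,dy$. They are bounded by (\ref{M}), and $\Gamma_0>0$ by (\ref{limit}) and (\ref{cone}). Lemma \ref{cal} with $e'=e$, together with (\ref{cone}), gives
\[
 \Gamma_n-\Gamma_{n-1}=\int\zeta^{(n)}(y,0)\cdot(A+A')\,dy\ge\kappa\int_{|y|>1/2}|\zeta^{(n)}(y,0)|\,|\varphi_e(y)|\,dy .
\]
So $\Gamma_n$ is non-decreasing and has a positive limit, which shows that $Z(0)\ne0$. The increments tend to zero, which shows that $Z(0)$ vanishes on the non-empty open set $\{|y|>\frac12,\ \varphi_e\ne0\}$.

Let $\Sigma$ be the singular set of $V$ at time $0$. Near a point of $(\R^3\setminus\Sigma)\times\{0\}$, the vorticity equation gives
\[
 |Z_s-\triangle Z|\le C\bigl(|Z|+|\nabla Z|\bigr),\qquad|\partial_s\nabla^kZ|\le C_k\sum_{i\le k+2}|\nabla^iZ| .
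\]
If $Z(0)$ vanishes on a small ball there, the second inequality and induction on $N$ give $|\nabla^kZ|\le C_{k,N}|s|^N$ on that ball, for all $k$ and $N$. Unique continuation then applies in any regular cylinder centered in this ball. Consequently, the interior of the zero set of $Z(0)$ is relatively closed in $\R^3\setminus\Sigma$. It is non-empty and $\R^3\setminus\Sigma$ is connected, so $Z(0)$ is supported in $\Sigma$.

But $\Sigma$ has zero one-dimensional Hausdorff measure, and (\ref{ZM}) forces $|Z(0)|(\Sigma)=0$. Thus $Z(0)=0$. This contradiction shows that $\omega$ is bounded.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{reversal} and \ref{criteria}]
We take $\kappa=\frac12$. Vorticity of magnitude $O((T-t)^{-a})$ is accounted for by the last term of (\ref{coh}), after an increase of $\Lambda_0$.

Suppose that the conclusion of Corollary \ref{reversal} fails. Then, near $(x_0,T)$, the directions of the vorticity above the level $(T-t)^{-a}$ have pairwise non-negative inner products on every ball of radius at most $\ell(t)=\frac12(T-t)^\gamma$. By Carath\'eodory's theorem, a point of their convex hull is a convex combination $\sum c_i\xi_i$ of four of them, and
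\[
 \Bigl|\sum c_i\xi_i\Bigr|^2\ge\sum c_i^2\ge\frac14 .
\]
Let $e$ point towards the point of the closed convex hull nearest to the origin. Then $\xi\cdot e\ge\frac12$ for all these directions, so the ball is coherent. Since $1/\ell\in L^q$ for $\frac52<q<\frac1\gamma$, Theorem \ref{main} applies after a shift of the initial time, and $(x_0,T)$ is regular.

In case (i), take $\ell=\frac12(1+g)^{-1/\alpha}$ and $q=\alpha s$. On a ball of radius at most $\ell$, the directions in question are within distance $1$ of any one of them, which serves as an axis. The statement about $\nabla\xi$ follows from Morrey's embedding, with $\alpha=1-\frac3p$.

In case (ii), the hypothesis says that $1-|\xi_B|^2\le\phi(r)^2$. For small $r$ we have $\xi_B\ne0$, and with $e=\xi_B/|\xi_B|$,
\[
 \int_BD_e(\omega)\le\int_B\bigl(|\omega|-\omega\cdot e\bigr)=(1-|\xi_B|)\int_B|\omega|\le\phi(r)^2\int_B|\omega| .
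\]
So Theorem \ref{main} applies with $\delta=\phi^2$ and a constant $\ell$.

In case (iii), apply the John-Nirenberg inequality to the cube circumscribed about a small ball $B$ of radius $r$ near $x_0$. Outside a set $W\subset B$ of measure $O(r^{3+c_0/M})$, the values of $\xi$ are within distance $\frac12$ of each other. Hence $\int_BD_e(\omega)\le2\int_W|\omega|$ for some $e$.

If $\omega\in L^\infty_tL^p_x$, the last integral is $O(r^{(3+c_0/M)/p'})$. The exponent exceeds $1$, so (\ref{coh}) holds with $\delta$ a positive power of $r$, up to a constant. If $M\le c_0/3$, the integral is $O(r^3\|\omega(t)\|_2)$, which is $O(r^{3/2})$ for $r\le\ell(t)=c\,(1+\|\omega(t)\|_2)^{-2/3}$. By the energy bound $1/\ell\in L^3(0,T)$, and Theorem \ref{main} applies again.
\end{proof}

\end{document}
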